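\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\St}{\mathbb S^2}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title{Classification up to semi-conjugacy of the actions of $\SL_3(\Z)$ on the $2$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
\emph{We prove that every non-trivial action of $\SL_3(\Z)$ on the $2$-sphere by homeomorphisms is semi-conjugate to the projective action or to its dual. We assume no differentiability, no invariant measure and no proximity to a linear action. The proof uses the elements of order $4$ to construct invariant open discs that play the part of the rational hemispheres.}
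\end{abstract}

\section{Introduction}

The group $\SL_n(\Z)$ acts on the sphere $\mathbb S^{n-1}$ of rays in $\R^n$. We call this the \emph{projective action}. The \emph{dual} of an action of $\SL_n(\Z)$ is its composition with the automorphism $g\mapsto {}^tg^{-1}$. One action is \emph{semi-conjugate} to another if there is a continuous equivariant surjection from the space of the first to that of the second.

For $n\geq3$, the Zimmer programme predicts that $n-1$ is the least dimension of a compact manifold on which $\SL_n(\Z)$ has an infinite action, and that the actions in this dimension come from the projective one. Let us recall some of what is known. For diffeomorphisms, the dimension bound is due to Brown, Fisher and Hurtado~\cite{BFH}, and the classification in dimension $n-1$ to An, Brown and Zhang~\cite{ABZ}. For homeomorphisms, Witte Morris treated the circle~\cite{Wi}, and Bridson and Vogtmann showed that $\SL_n(\Z)$ acts trivially on spheres of dimension less than $n-1$~\cite{BV}.

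On $\mathbb S^{n-1}$ itself, topological actions cannot be expected to be conjugate to the projective one, because orbits may be blown up~\cite{BM,GC}. The problem is therefore to decide whether every non-trivial action is semi-conjugate to the projective action or its dual. Gonen Cohen recently asked this for the larger groups $\SL_n(\mathbb Q)$~\cite[Question~9]{GC}. The semi-conjugacy theorems for higher-rank lattices that we know of on such boundaries are local, in that they concern small perturbations of the standard action; see~\cite{CINS,Ki} for cocompact lattices. We solve the global problem for $\SL_3(\Z)$.

\begin{thm}\label{th:main}
Every non-trivial action of $\SL_3(\Z)$ on $\St$ by homeomorphisms is semi-conjugate to the projective action or to its dual.
\end{thm}

\begin{cor}\label{cor:rp}
Every non-trivial action of $\SL_3(\Z)$ on $\R P^2$ by homeomorphisms is semi-conjugate to the standard action or to its dual.
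\end{cor}

In the projective action, a primitive integral covector $\phi$ determines an open hemisphere $\{\phi>0\}$, on which a subgroup isomorphic to $\Z^2$ acts by translations. Our aim is to recover these hemispheres in an arbitrary action. Since the group preserves orientation, there are no fixed circles of reflections to bound them. In Section~\ref{sec:planes} we study open discs on which $\Z^2$ acts by translations. In Section~\ref{sec:p4} we produce such discs from elements of order $4$. This gives the following result, which is the key to Theorem~\ref{th:main}, and which may be viewed as an analogue of Ker\'ekj\'art\'o's theorem for the wallpaper group $p4$.

\begin{prop}\label{prop:dich}
Let $W=\Z^2\rtimes\ang r$, where $r$ acts on $\Z^2$ as a quarter-turn. Suppose that $W$ acts faithfully on $\St$ by orientation-preserving homeomorphisms, and let $N$ be a fixed point of $r$. Then either $W$ fixes $N$, or $N$ lies in a $W$-invariant open disc on which the action of $\Z^2$ is conjugate to its action on $\R^2$ by translations.
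\end{prop}

In Section~\ref{sec:hemi} we deduce that an action of $\SL_3(\Z)$, or its dual, has an equivariant family of open discs $U_\phi$. In Section~\ref{sec:semi} we show that these discs overlap in the same way as hemispheres, and we construct the semi-conjugacy.

Besides standard plane topology, we use three classical results. The first is Margulis' normal subgroup theorem~\cite{Mg}, by which a non-trivial normal subgroup of $\SL_3(\Z)$ has finite index. The second is the theorem of Brouwer, Ker\'ekj\'art\'o and Eilenberg that a finite group of orientation-preserving homeomorphisms of the sphere, the plane or the closed disc is conjugate to a group of rotations~\cite{CK,Ko}. The third is Weil's theorem on simple curves in the torus, which is stated below. Lemma~\ref{lem:chord} is a form of the classical universal chord theorem.

\section{Invariant planes of $\Z^2$-actions}\label{sec:planes}

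In this section, $\Lambda\cong\Z^2$ acts on $\St$ by orientation-preserving homeomorphisms. We write $t_v$ for the homeomorphism corresponding to $v\in\Lambda$, and we set $E_v=t_v(E)$ for $E\subset\St$.

\begin{defn}
A \emph{$\Lambda$-plane} is a $\Lambda$-invariant open set $U\subset\St$ that admits an equivariant homeomorphism, called a \emph{chart}, onto $\Lambda\otimes\R$. A \emph{ray} of $U$ is an injective path $[0,\infty)\to U$ that tends to infinity in the chart. It \emph{lands} at $x$ if it converges to $x$ in $\St$. It \emph{has direction} $\lambda$ if $z/|z|\to\lambda$ along it in the chart.
\end{defn}

Two charts differ by a bounded amount. If a homeomorphism normalises $\Lambda$ and preserves $U$, then in the chart it is at bounded distance from the linear map that it induces, since the difference is periodic.

We shall often use the following facts. If two open discs do not cover $\St$, every component of their intersection is simply connected. If $U$ is a $\Lambda$-plane and an open disc $U'$ meets both $U$ and its complement, then every component of $U\cap U'$ contains a ray of $U$ that lands in $U'$. To find one, follow an arc in $U'$ until it leaves $U$.

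\begin{thm}[Weil \cite{We,Mk}]\label{th:weil}
A path $[0,\infty)\to\R^2$ that tends to infinity and projects injectively to $\R^2/\Z^2$ has a direction.
\end{thm}

\begin{lem}\label{lem:cross}
Let $K,K'$ be rays of a $\Lambda$-plane with non-parallel directions $\lambda,\lambda'$. If $v\in\Lambda$ is large and its direction is close to that of $\lambda-\lambda'$, then $K$ meets $K'_v$, at a point that tends to infinity with $v$.
\end{lem}

\begin{proof}
After rescaling by $1/|v|$, the rays $K$ and $K'_v$ follow thin neighbourhoods of two half-lines that cross transversely away from their origins. Each therefore contains an arc joining a pair of opposite sides of a small parallelogram around the crossing point, one pair for each ray. Such arcs meet.
\end{proof}

\begin{lem}\label{lem:par}
Let $U\neq U'$ be $\Lambda$-planes that intersect.
\begin{enumerate}
\item[(a)] No component of $U\cap U'$ is $\Lambda$-invariant. In particular, neither plane contains the other.
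\item[(b)] Every ray of $U$ that lands in $U'$ has a direction, and all these directions are parallel.
\item[(c)] No homeomorphism that normalises $\Lambda$ and acts on it as a quarter-turn preserves both $U$ and $U'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Each $t_v$ has a fixed point in $\St$, and for $v\neq0$ it lies outside $U\cup U'$. So the components of $U\cap U'$ are simply connected. A connected, simply connected, periodic open subset of $\R^2$ is the whole plane. Hence an invariant component would be equal to both $U$ and $U'$.

(b) A tail of such a ray lies in a small disc of $U'$ that is disjoint from its translates, so Theorem~\ref{th:weil} applies. Suppose that two such rays have non-parallel directions, and that their tails lie in the components $O$ and $O'$ of $U\cap U'$. By Lemma~\ref{lem:cross}, $O=O'_v$ for all large $v$ in an open cone. The differences of these $v$ generate $\Lambda$, which contradicts~(a).

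(c) By~(a), some ray of $U$ lands in $U'$. Its image under the homeomorphism would be another such ray, with perpendicular direction.
\end{proof}

\section{Actions of the wallpaper group $p4$}\label{sec:p4}

In this section, we prove a slightly stronger form of Proposition~\ref{prop:dich}. We keep its hypotheses, and identify $\Lambda=\Z^2$ with $\Z[i]$ so that $r$ acts as multiplication by~$i$. If $E$ is $r$-invariant, the element $t_ur$, which has order $4$, sends $E_v$ to $E_{u+iv}$.

\begin{prop}\label{prop:plane}
Let $D$ be an $r$-invariant closed disc containing $N$ in its interior, and suppose that $D\cap D_1=\emptyset$. Then $D$ is contained in an $r$-invariant $\Lambda$-plane.
\end{prop}

By Lemma~\ref{lem:par}(c), there is at most one $r$-invariant $\Lambda$-plane containing $N$. Proposition~\ref{prop:dich} follows from Proposition~\ref{prop:plane}: if $t_1$ fixes $N$ then so does $W$, and otherwise any sufficiently small $D$ will do.

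\begin{lem}\label{lem:chord}
Let $\rho$ be an orientation-preserving homeomorphism of $\St$ of order~$4$, and let $E$ be arcwise connected. If $E$ meets $\rho^2E$, then $E$ meets $\rho E$.
\end{lem}

\begin{proof}
We may assume that $\rho$ is a rotation. Suppose that $E\cap\rho E=\emptyset$. Then $E$ avoids the poles. A path in $E$ from some $x$ to $\rho^2x$, followed by its image under $\rho^2$, is a loop $\Gamma$ with odd winding number. So $\Gamma$ separates the poles. The connected set $\rho\Gamma$ is disjoint from $\Gamma$ and attains the same extreme latitudes. It may therefore be joined to both poles in the complement of $\Gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
The two fixed points of $t_1r$ lie outside $D$, because $t_1rD=D_1$. Choose an $r$-invariant finite tree $T$, disjoint from $D$, that contains these points and the second fixed point of $r$. It may be obtained as the preimage of an arc in $\St/\ang r$. Enlarge $D$ continuously through $r$-invariant closed discs that exhaust $\St\setminus T$. As $\St\setminus T$ is open and dense, there is a first disc $\delta$ of this family for which $\delta\cap\delta_1\neq\emptyset$. Its interior $\Delta$ contains $D$, and
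\begin{equation}\label{eq:touch}
\Delta\cap\delta_e=\emptyset\quad\text{for } e\in\{\pm1,\pm i\}.
\end{equation}
Let $R=\{w\in\Lambda:\delta\cap\delta_w\neq\emptyset\}$. This set is invariant under multiplication by $i$. In the first four steps, we show that $R=\{0,\pm1,\pm i\}$.

\medskip\noindent\emph{Step 1: $1+i\notin R$.} Suppose that $y\in\delta\cap\delta_{1+i}$. Set $\rho=t_1r$ and $E=\Delta\cup\{y\}\cup\Delta_{1+i}$. By Lemma~\ref{lem:chord}, $E$ meets $\rho E=\Delta_1\cup\{\rho y\}\cup\Delta_i$. By~\eqref{eq:touch}, this forces $\rho y=y$. But $\delta$ misses $T$.

\medskip\noindent\emph{Step 2: if $(1+i)u\in R$ then $u\in R$.} Apply Lemma~\ref{lem:chord} to $\delta$ and $t_ur$. In particular, $2$ and $2+2i$ do not belong to $R$.

\medskip\noindent\emph{Step 3: $2+i$ and $1+2i$ do not belong to $R$.} Identify $\delta$ with a round disc on which $r$ is a rotation, so that each $\delta_v$ has radii. Choose $x\in\delta\cap\delta_1$, and join $N$ to $N_1=t_1N$ by the two radii ending at $x$. The group $W_0=(1+i)\Lambda\rtimes\ang r$ acts simply transitively on the edges of the unit square grid, so this defines a $W_0$-equivariant map of the grid into $\St$. The four edges at $N_v$ are permuted cyclically by $t_vrt_v^{-1}$. Hence, for a suitable orientation of $\St$, they occur at every vertex in the anticlockwise order east, north, west, south.

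For $k\in\Z/4$, set $s_k=\delta_{i^k}$ and $c_k=\delta_{i^k(1+i)}$. By Steps 1 and 2, the $s_k$ are pairwise disjoint, and the $c_k$ are disjoint from each other and from $\delta$. We must show that $c_0$ misses $s_2\cup s_3$. If not, construct a Jordan curve $J$ as follows. Go along the grid from $N$ east to the centre of $s_0$, and then north as far as $c_0$. Continue through the interior of $c_0$ until the first point of $s_2\cup s_3$, lying in $s_k$ say. Then follow a radius to the centre of $s_k$, and return to $N$ along the grid.

Suppose that $k=2$. The curves $J$ and $rJ$ cross at $N$. By~\eqref{eq:touch} and the disjointness just noted, they have no other common point. This is impossible.

Suppose that $k=3$. For the same reasons, $J$ is disjoint from $s_1$, $s_2$ and $c_3$. At $N$, the curve arrives from the south and leaves to the east, so the western edge, which leads to $s_2$, is on its left. At the centre of $s_0$, it arrives from the west and leaves to the north, so the southern edge, which leads to $c_3$, is on its right. Thus $J$ separates $c_3$ from $s_2$. But $c_3\cap s_2=r^{-1}(c_0\cap s_3)\neq\emptyset$, again a contradiction.

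\medskip\noindent\emph{Step 4: $R$ contains no $w$ with $|w|^2\geq2$.} Choose such a $w$ of least modulus. By Steps 1 to 3, $w$ is not divisible by $1+i$, and $|w|\geq3$. Write $w+1=(1+i)u$, and set $\rho=t_ur$ and $E=\delta\cup\delta_w\cup\delta_{w+1}$. The set $E$ is arcwise connected, and $\rho^2\delta=\delta_{w+1}$. So $E$ meets $\rho E$.

Relative to the centre $(w+1)/2$ of $\rho$, the indices of the three discs of $E$ are of the form $(\pm w\pm1)/2$. Hence $R$ contains an element $w'=\frac12(\pm1\pm i)w+\frac12(\pm1\pm i)$. It satisfies
\[
\sqrt2\leq\frac{|w|-1}{\sqrt2}\leq|w'|\leq\frac{|w|+1}{\sqrt2}<|w|,
\]
which contradicts the choice of $w$.

\medskip\noindent\emph{Step 5: the plane.} We now know that the discs $\delta_v$ have disjoint interiors, that only neighbours touch, and that no three have a common point. So the map of the grid into $\St$ is injective.

The boundary of a unit square is sent to a Jordan curve. The rest of the grid is connected, so it lies on one side of this curve. Call the other side the \emph{face} of the square. Faces miss the grid, so two faces that meet contain each other and are equal. By the Schoenflies theorem, the map of the grid extends to a $(1+i)\Lambda$-equivariant continuous injection $\R^2\to\St$. Its image $U$ is open by invariance of domain, and is an $r$-invariant $(1+i)\Lambda$-plane. It contains $\Delta$, since each of the four sectors into which the grid cuts $\Delta$ meets a face and misses the grid.

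The set $t_1U$ is also an $r$-invariant $(1+i)\Lambda$-plane, and it meets $U$ at $N_1$. So $t_1U=U$ by Lemma~\ref{lem:par}(c). The torsion-free group $\Lambda$ thus acts freely, properly and cocompactly on $U$. The quotient is a torus, and so $U$ is a $\Lambda$-plane.
\end{proof}

\section{The hemispheres of an action of $\SL_3(\Z)$}\label{sec:hemi}

From now on, we fix a non-trivial action of $G=\SL_3(\Z)$ on $\St$. Let $x_1,x_2,x_3$ be the coordinates of $\R^3$, and let $e_{jk}$ be the elementary matrix that adds $x_k$ to $x_j$.

Since $G$ is perfect, the action preserves orientation. It is also faithful. Otherwise its image would be a non-trivial finite perfect group of rotations, that is, $A_5$. But nilpotent subgroups of $A_5$ are abelian, so $e_{13}=[e_{12},e_{23}]$ would act trivially, and its conjugates generate $G$.

Let $L\cong\SL_2(\Z)$ be the upper left block, let $r\in L$ be the quarter-turn, and set
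\[
\iota=r^2,\qquad \sigma=\operatorname{diag}(1,-1,-1),\qquad A=\ang{e_{13},e_{23}},\qquad {}^t\!A=\ang{e_{31},e_{32}}.
\]
Choose one of the two fixed points of $\iota$, and call it $N$. The group $L$ fixes $N$, as it is generated by finite-order elements having $\iota$ as a power. Since $\ang{\iota,\sigma}$ is conjugate to a Klein four-group of rotations, $\sigma$ exchanges the two fixed points of $\iota$.

\begin{lem}\label{lem:dual}
After replacing the action by its dual if necessary, there is an $r$-invariant $A$-plane $U$ containing $N$ such that $U\cap e_{31}U\neq\emptyset$.
\end{lem}

\begin{proof}
Duality exchanges $A$ and ${}^t\!A$, and fixes $r$. These two subgroups generate $G$, so they do not both fix $N$. We may suppose that $A$ moves $N$, and Proposition~\ref{prop:dich} then provides $U$.

Suppose that $U\cap e_{31}U=\emptyset$. Apply Proposition~\ref{prop:plane} for the group ${}^t\!A\rtimes\ang r$ to $r$-invariant closed discs that exhaust $U$. By uniqueness, $U$ lies in a single $r$-invariant ${}^t\!A$-plane $V$. Then $V\cap e_{13}V\supset U$, so the dual action has the required property.
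\end{proof}

We assume henceforth that the conclusion of Lemma~\ref{lem:dual} holds.

\begin{prop}\label{prop:inv}
The plane $U$ is $L$-invariant, and $U\cap\sigma U=\emptyset$.
\end{prop}

\begin{proof}
The set $\sigma U$ is an $r$-invariant $A$-plane. It differs from $U$, because an invariant open disc contains only one fixed point of $r$. So it is disjoint from $U$ by Lemma~\ref{lem:par}(c).

Now let $g\in L$, and suppose that $U'=gU$ differs from $U$. It is an $A$-plane that contains $N$ and is invariant under $\iota$ and $r'=grg^{-1}$. Let $O$ be the component of $U\cap U'$ containing $N$. By Lemma~\ref{lem:par}(a), $O_w\neq O$ for some $w\in A$.

Lift an arc of $U'/\ang\iota$ that starts at the image of $N$, stopping when it leaves $O/\ang\iota$. This gives an $\iota$-invariant line $\ell\subset O$ through $N$, whose two ends are rays of $U$ landing in $U'$. Let $\pm\lambda$ be their directions. The line $r\ell$ is properly embedded in $U$, its ends have directions $\pm r\lambda$, and its closure is a compact arc in the $A$-plane $rU'$.

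\medskip\noindent\emph{Claim. Every arc in $U'$ from $O_w$ to $O_{-w}$ meets every $A$-translate of $r\ell$.}

By Lemma~\ref{lem:par}(b), the endpoints of $r\ell$ are not in $U'$. So $Z=r\ell\cap O$ is a $1$-submanifold that is closed in the plane $U'$. We may therefore colour $U'\setminus Z$ with two colours, so that the colour changes on crossing $Z$. The involution $\iota$ preserves $Z$ and exchanges its two sides at $N$, so it exchanges the colours. Hence the connected sets $O_w$ and $O_{-w}=\iota O_w$ have opposite colours.

Consider an arc joining them. Only finitely many of its maximal open subarcs in $O$ meet $Z$, and the colour changes between the two ends of at least one of these. These ends are rays of $U$ landing in $U'$, so their directions are among $\pm\lambda$. They lie on opposite sides of $r\ell$, so their directions are opposite. The subarc thus crosses every translate of $r\ell$. This proves the claim.

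\medskip
By translation, the claim also holds for arcs from $O_{v+w}$ to $O_{v-w}$, for any $v\in A$. Let $K\subset O$ be a ray of $U'$ that lands in $U$. It has a direction, and $r'K$ is a ray of $U'$ with perpendicular direction that lands at some point $y$. By Lemma~\ref{lem:cross}, every tail of $r'K$ meets both $K_{v+w}$ and $K_{v-w}$ for some $v$. By the claim, every tail meets every translate of $r\ell$. So $y$ belongs to every $A$-translate of the closure of $r\ell$. This is impossible, because that closure is compact in $rU'$, where $A$ acts properly.
\end{proof}

In what follows, \emph{covector} means primitive integral covector. Two covectors are \emph{adjacent} if they form part of a basis of the dual lattice. The group $G$ is transitive on covectors and on ordered adjacent pairs, and the stabiliser of $x_3$ is $A\rtimes L$. By Proposition~\ref{prop:inv}, we may define
\[
U_\phi=gU,\qquad\text{where }\phi=x_3\circ g^{-1}.
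\]
Transporting a chart of $U$, we obtain homeomorphisms $c_\phi\colon U_\phi\to\{\phi=1\}\subset\R^3$ that are equivariant for $gAg^{-1}$. They are well defined up to a bounded error.

We have $U_\phi\cap U_{-\phi}=\emptyset$. If $\phi$ and $\psi$ are adjacent, then $U_\phi\cap U_\psi\neq\emptyset$ by Lemma~\ref{lem:dual}. Likewise $U_\psi$ meets $U_{-\phi}$, so $U_\psi\not\subset U_\phi$. Finally, the involution $\iota\sigma$ reverses both $x_1$ and $x_3$, so its fixed points lie outside $U_{x_1}\cup U_{x_3}$. Hence the components of $U_\phi\cap U_\psi$ are simply connected.

\section{Construction of the semi-conjugacy}\label{sec:semi}

We first determine coarsely how adjacent discs overlap. We then use the third coordinate to obtain exact inclusions, from which Theorem~\ref{th:main} follows.

\subsection{The intersection of adjacent discs}

Write $(\xi,\eta)$ for the coordinates $(x_1,x_2)$ in the chart of $U=U_{x_3}$. The elements $t=e_{23}$ and $\tau=e_{21}$ preserve $U$ and $U_{\pm x_1}$. On $U$, we have
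\[
t(\xi,\eta)=(\xi,\eta+1),\qquad \tau(\xi,\eta)=(\xi,\eta+\xi)+O(1),
\]
while on $U_{\pm x_1}$, $\tau$ acts as a non-trivial translation.

\begin{prop}\label{prop:half}
There exist $\varepsilon\in\{\pm1\}$ and $C>0$ such that $U_{\varepsilon x_1}$ contains the half-plane $\{\xi>C\}$ of $U$.
\end{prop}

A \emph{radial arc of slope $M$ and scale $R$} is an arc in the trapezium $\{R\leq\xi\leq10R,\ |\eta/\xi-M|\leq3\}$ that joins its two vertical sides.

\begin{lem}\label{lem:radial}
If a component $O$ of $U\cap U_{\pm x_1}$ contains radial arcs of a fixed slope $M$ and of arbitrarily large scale, then it contains a half-plane $\{\xi>C\}$.
\end{lem}

\begin{proof}
Let $J\subset O$ be a radial arc of large scale $R$, and let $J'=\tau^{12}J$. On $J$ we have $|\eta-M\xi|\leq3\xi$, and on $J'$ we have $9\xi-O(1)\leq\eta-M\xi\leq15\xi+O(1)$. Both arcs cross the strip $2R\leq\xi\leq9R$. For $37R\leq k\leq53R$, the arc $t^kJ$ is above $J'$ on the left side of this strip and below it on the right side, so they meet.

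Thus $t^kO=\tau^{12}O$ for two consecutive values of $k$. It follows that $tO=O$ and $J'\subset O$. The $t$-translates of $J\cup J'$ then form a connected, $t$-invariant subset of $O$ lying in the strip $R/2\leq\xi\leq11R$.

Take two such sets whose scales are far apart, and join them by a path in $O$. Any point between the two strips is surrounded by a loop formed from these sets and two distant $t$-translates of the path. As $O$ is simply connected, it contains that point. Letting the larger scale tend to infinity gives the result.
\end{proof}

\begin{lem}\label{lem:sweep}
Let $K$ be a ray of $U$ that lands at $y\in U_{\pm x_1}$. Suppose that $K$ contains points $z_n\to\infty$ for which $\xi>0$ and $\eta/\xi\to M\in\R$. Then $K$ contains radial arcs of slope $M$ and of arbitrarily large scale.
\end{lem}

\begin{proof}
Let $R_n=\xi(z_n)$. Follow $K$ from $z_n$ until it leaves the trapezium $\{R_n/10\leq\xi\leq10R_n,\ |\eta/\xi-M|\leq3\}$. If it leaves through a vertical side for infinitely many $n$, we are done. Otherwise, for $M_0=M+1$ or $M_0=M-3$ and for infinitely many $n$, we obtain an arc $J_n\subset K$ that crosses
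\[
T_n=\{R_n/10\leq\xi\leq10R_n,\ M_0\leq\eta/\xi\leq M_0+2\}
\]
from bottom to top. These arcs converge to $y$ in $\St$.

Choose a hyperbolic matrix $g\in L$ with positive eigenvalues, both of whose eigenlines have slope in the interval $(M_0+1,M_0+2)$. For large $n$, the arcs $J_n$ and $\tau J_n$ both cross the contracting line. After rescaling by $1/R_n$, they stay in a fixed compact set, and their endpoints are at a definite distance from that line, on opposite sides of it.

Fix a large $k$. For large $n$, each of the rescaled arcs $g^kJ_n$ and $g^k\tau J_n$ lies in a thin neighbourhood of the expanding line, passes close to the origin, and reaches $\xi>10$. So each crosses $T_n$ from left to right, and therefore meets $J_n$. In the limit, $g^ky=y=g^k\tau y$. Hence $\tau y=y$, which is impossible in $U_{\pm x_1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:half}]
Suppose that the statement is false. The involution $\iota$ reverses $\xi$ and exchanges $U_{x_1}$ and $U_{-x_1}$. So Lemmas~\ref{lem:radial} and~\ref{lem:sweep} give the following two facts.
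\begin{enumerate}
\item[(i)] No ray of $U$ contained in $U_{x_1}$ has horizontal direction.
\item[(ii)] Every ray of $U$ that lands in $U_{x_1}$ has vertical direction. By transitivity, if $\phi$ and $\psi$ are adjacent, every ray of $U_\phi$ that lands in $U_\psi$ has a direction lying in $\ker\phi\cap\ker\psi$.
\end{enumerate}
Let $K\subset U\cap U_{x_1}$ be a ray of $U$ that lands in $U_{x_1}$. It has vertical direction, so $rK$ has horizontal direction, and $rK$ lies in $U_{x_2}$ or $U_{-x_2}$. By Lemma~\ref{lem:cross}, some $A$-translate $H$ of $rK$ meets $K$. We have $H\subset U\cap U_\psi$, where $\psi=\pm x_2+kx_3$ for some $k$.

The ray $H$ meets $U_{x_1}$, but by~(i) it is not contained in it. So a subarc of $H$ is a ray of $U_{x_1}$ that lands at a point of $U_{x_3}\cap U_\psi$. By~(ii), its direction is annihilated by $x_1$, $x_3$ and $\psi$. These covectors form a basis, so this is a contradiction.
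\end{proof}

By equivariance, for every adjacent pair $\phi,\psi$ there is a constant $C$ such that, for all $k\in\Z$ and $z\in U_\phi$,
\begin{equation}\label{eq:half}
(\psi+k\phi)(c_\phi(z))>C\quad\Longrightarrow\quad z\in U_{\varepsilon(\psi+k\phi)}.
\end{equation}
The constant does not depend on $k$, because the translations of $U_\phi$ permute the covectors $\psi+k\phi$ transitively.

\subsection{Proof of Theorem~\ref{th:main}}

Let $x\in\partial U_\phi$. We call $\theta$ a \emph{direction of $x$} if there is a sequence $z_n\to x$ in $U_\phi$ for which $c_\phi(z_n)/|c_\phi(z_n)|\to\theta$. Every boundary point has a direction, and it is a unit vector of $\ker\phi$.

\begin{lem}\label{lem:bdry}
Let $\theta$ be a direction of $x\in\partial U_\phi$, and let $\psi$ be adjacent to $\phi$. Then $x\in U_\psi$ if and only if $\psi(\theta)>0$.
\end{lem}

\begin{proof}
Let $(z_n)$ be as in the definition. By~\eqref{eq:half}, if $\chi'$ is adjacent to $\phi$ and $\chi'(\theta)>0$, then $z_n\in U_{\varepsilon\chi'}$ for large $n$. Complete $\phi,\psi$ to a basis $\phi,\psi,\chi$. Each covector $\pm\chi+j\phi+k\psi$ is adjacent to both $\phi$ and $\psi$.

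Suppose that $x\in U_\psi$. Then $c_\psi(z_n)$ is bounded. Applying~\eqref{eq:half} in $U_\psi$, we see that for large $k$ and $n$, the point $z_n$ lies in $U_{\varepsilon\chi'}$ for both of the covectors $\chi'=\pm\chi+k\psi$. If $\psi(\theta)\leq0$, one of them is negative on $\theta$ when $k$ is large. Then $z_n$ also lies in $U_{-\varepsilon\chi'}$, which is impossible. So $\psi(\theta)>0$.

In this situation, $z_n\in U_\psi\cap U_{\varepsilon\psi}$ for large $n$. The situation does occur, since $U_\psi$ meets $\partial U_\phi$. We conclude that $\varepsilon=1$.

Conversely, suppose that $\psi(\theta)>0$ but $x\notin U_\psi$. Then $z_n\in U_\psi$ for large $n$, and a subsequence defines a direction $\theta'\in\ker\psi$ of $x\in\partial U_\psi$. Choose the sign and $j$ so that $\pm\chi+j\phi$ is negative on $\theta'$. For large $k$, the covector $\chi'=\pm\chi+j\phi+k\psi$ is positive on $\theta$ and negative on $\theta'$. So $z_n\in U_{\chi'}\cap U_{-\chi'}$ for some $n$, a contradiction.
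\end{proof}

\begin{prop}\label{prop:incl}
The discs $U_\phi$ cover $\St$. If $\phi$ and $\psi$ are adjacent, then
\[
U_\phi\cap U_\psi\subset U_{\phi+\psi}\subset U_\phi\cup U_\psi.
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:bdry}, the boundary of each of the six discs $U_{\pm x_j}$ is covered by the others. Their union is thus open and closed, and so is equal to $\St$.

A direction of a point of $\partial U_{\phi+\psi}$ cannot be positive for both $\phi$ and $\psi$. So this boundary misses $U_\phi\cap U_\psi$, and each component of $U_\phi\cap U_\psi$ either lies in $U_{\phi+\psi}$ or is disjoint from it. Now $\phi+\psi$ and $\psi$ agree on $\ker\phi$, so by Lemma~\ref{lem:bdry},
\begin{equation}\label{eq:same}
\partial U_\phi\cap U_\psi=\partial U_\phi\cap U_{\phi+\psi}.
\end{equation}
Every component of $U_\phi\cap U_\psi$ has a boundary point in $\partial U_\phi\cap U_\psi$, and hence meets $U_{\phi+\psi}$. This proves the first inclusion.

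By~\eqref{eq:same} and the same equality with $\phi$ and $\psi$ exchanged, the non-empty open set $(U_\phi\cup U_\psi)\cap U_{\phi+\psi}$ is closed in the connected set $U_{\phi+\psi}$. This proves the second inclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For $x\in\St$, let $\Phi=\{\phi:x\in U_\phi\}$. This set is non-empty and contains no pair of opposite covectors. By Proposition~\ref{prop:incl}, both $\Phi$ and its complement are closed under sums of adjacent pairs.

Let $\Pi$ be a rational $2$-plane of covectors that meets $\Phi$. We order its covectors circularly by direction. Every covector lying between two adjacent covectors $\alpha,\beta$ is obtained from them by repeated Farey addition. So if $\alpha$ and $\beta$ both lie in $\Phi$, or both lie outside it, the same holds for all covectors between them. Otherwise, $\Phi$ cuts this interval in exactly one place. Applying this to the four quadrants of a basis containing an element of $\Phi$, we see that $\Phi\cap\Pi$ is an interval in the circular order. Its length is at most $\pi$.

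If its length were less than $\pi$, there would be an open arc of directions that, together with the opposite arc, misses $\Phi$. This arc contains an adjacent pair $\alpha,\beta$. Then $\pm\alpha$ and $\pm\beta$ lie outside $\Phi$, and hence so does every covector of $\Pi$. This is not the case. So $\Phi\cap\Pi$ is a half-circle, up to its endpoints.

It follows that the positive rational multiples of the elements of $\Phi$ are closed under addition. In particular, $0$ is not in the convex hull of $\Phi$. Hence there is a unit vector $f(x)\in\R^3$ on which every element of $\Phi$ is non-negative. Let $\psi$ be a covector with $\psi(f(x))>0$, and let $\Pi$ be a rational $2$-plane containing $\psi$ and an element of $\Phi$. The half-circle $\Phi\cap\Pi$ is contained in the closed half-circle of directions that are non-negative on $f(x)$, so it contains the interior of the latter. Thus $\psi\in\Phi$. We have shown that for every covector $\phi$,
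\begin{equation}\label{eq:f}
\phi(f(x))>0\quad\Longrightarrow\quad x\in U_\phi\quad\Longrightarrow\quad\phi(f(x))\geq0.
\end{equation}

These implications determine $f(x)$ uniquely, so $f$ is equivariant with respect to the projective action. If $x_n\to x$ and $\phi(f(x))>0$, then $x_n\in U_\phi$ for large $n$. Hence $\phi$ is non-negative on every accumulation point of $(f(x_n))$. As this holds for all such $\phi$, the only accumulation point is $f(x)$, and $f$ is continuous. Finally, the image of $f$ is closed and invariant, and the projective action is minimal, so $f$ is surjective.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rp}]
Each homeomorphism of $\R P^2$ has a unique orientation-preserving lift to $\St$. We thus obtain a non-trivial action on $\St$ that commutes with the antipodal map $\alpha$, and we replace it by its dual if Lemma~\ref{lem:dual} requires this. The set $\alpha U$ is an $r$-invariant $A$-plane containing $\alpha N=\sigma N$, so $\alpha U=\sigma U$ by Lemma~\ref{lem:par}(c). Therefore $\alpha U_\phi=U_{-\phi}$ for all $\phi$. By~\eqref{eq:f}, $f\circ\alpha=-f$, and so $f$ descends to $\R P^2$.
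\end{proof}

\begin{rem}
The proof relies on elements of order $4$ and on the Jordan curve theorem. It says nothing about torsion-free subgroups of finite index in $\SL_3(\Z)$, nor about the actions of $\SL_n(\Z)$ on $\mathbb S^{n-1}$ for $n\geq4$.
\end{rem}

\end{document}
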